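\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\rf}[1]{{(\ref{#1})}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\fiproof}{{\hspace*{\fill} $\square$ \vspace{2pt}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title[Loss of smoothness in Lipschitz domains]{Loss of smoothness for the Beltrami equation and transmission problems in Lipschitz domains}
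\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<|k|<1$. We construct a Lipschitz domain $\Omega\subset\C$ such that the quasiconformal mapping with Beltrami coefficient $k\chi_\Omega$ sends $\partial\Omega$ onto a curve of Hausdorff dimension larger than $1$. The same method shows that two constant anisotropic conductivities give $H^s$ regularity, for all $s<3/2$ and across all Lipschitz interfaces, if and only if their difference is semidefinite. It also shows that, in every dimension $n\geq2$, each non-real number lies in the essential spectrum of the double layer potential on $L^2(\partial\Omega)$ for some Lipschitz domain $\Omega$. So the spectral radius of this operator, which according to a conjecture of Kenig should not exceed $1/2$, can be arbitrarily large.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we study elliptic equations whose coefficients are constant on each side of a Lipschitz interface. We show that the boundary regularity predicted by the linear theory of singular integrals can fail, however close the two constants are. For real conductivities we determine exactly when this happens.

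Let $\Omega\subset\C$ be a bounded domain and $|k|<1$. The principal solution of the Beltrami equation
\begin{equation}\label{eqbelt}
\bar\partial f=k\,\chi_\Omega\,\partial f
\end{equation}
is the unique quasiconformal solution with $f(z)=z+O(1/z)$ at infinity. If $B$ denotes the Beurling transform, then
\begin{equation}\label{eqneum}
\partial f=1+k\,B\chi_\Omega+k^2B(\chi_\Omega B\chi_\Omega)+\cdots,
\end{equation}
with convergence in $L^2$. See \cite{AIM}.

The term $B\chi_\Omega$ was studied by Cruz and Tolsa \cite{CT}. For a Lipschitz domain and $\alpha p>1$, they proved that $B\chi_\Omega\in W^{\alpha,p}(\Omega)$ if the unit normal is in the Besov space $B_{p,p}^{\alpha-1/p}(\partial\Omega)$ (for a converse, see \cite{Tolsa}). For $\alpha p<1$, they showed that no condition on the normal is needed. The purpose of such estimates is to obtain information about $f$. For domains of class $C^{1+\ve}$ this has been achieved: $f$ is bilipschitz \cite{MOV}, and there is a precise Sobolev theory \cite{CMO}, \cite{Prats}, \cite{APS}.

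For a general Lipschitz domain, every term of \rf{eqneum} belongs to $W^{\alpha,p}(\Omega)$ when $\alpha p<1$. Our first theorem says that their sum need not, and that $f$ may turn $\partial\Omega$ into a fractal.

\begin{theorem}\label{teo1}
Let $k\in\C$ with $0<|k|<1$. There exist a bounded Lipschitz domain $\Omega\subset\C$ and $\delta>0$ such that the principal solution $f$ of \rf{eqbelt} satisfies
$$\dim_H f(\partial\Omega)>1,$$
and $\partial f\notin W^{\alpha,p}(\Omega)$ for all $1<p<\infty$ and $\alpha>\max(0,1/p-\delta)$.
\end{theorem}

The real part of $f$ solves a particular case of the transmission problem
\begin{equation}\label{eqtrans}
\dv(\sigma\nabla u)=0,\qquad \sigma=A_+\,\chi_\Omega+A_-\,\chi_{\R^n\setminus\Omega},
\end{equation}
where $A_+$ and $A_-$ are constant matrices. For interfaces of class $C^{1+\ve}$ the gradient of $u$ is bounded; see \cite{LV}. For Lipschitz interfaces, Escauriaza, Fabes and Verchota \cite{EFV} proved that the nontangential maximal function of $\nabla u$ is in $L^2(\partial\Omega)$ when $A_\pm$ are positive scalars. The extensions to anisotropic media by Escauriaza and Seo \cite{ES} and by Savar\'e \cite{Savare} assume that $A_+-A_-$ has a sign. This hypothesis turns out to be necessary.

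\begin{theorem}\label{teo2}
Let $n\geq2$ and let $A_+,A_-$ be real, symmetric, positive definite $n\times n$ matrices.
\begin{itemize}
\item[(a)] If $A_+-A_-$ is positive or negative semidefinite then, for every Lipschitz domain $\Omega$, each solution of \rf{eqtrans} in an open set $V$ belongs to $H^s_{loc}(V)$ for all $s<3/2$.
\item[(b)] Otherwise, there exist a bounded Lipschitz domain $\Omega$, a solution $u$ of \rf{eqtrans} in an open set $V$, a function $\psi\in C_c^\infty(V)$ and $s<3/2$ such that $\psi u\notin H^s(\Omega)$.
\end{itemize}
\end{theorem}

Part (a) is essentially due to Savar\'e, and the new statement is (b). In the example of (b) the nontangential maximal function of $\nabla u$ is not locally in $L^2(\partial\Omega)$. In the example of Theorem \ref{teo1}, that of $\nabla f$ is not even in $L^1(\partial\Omega)$.

Our last result concerns complex scalar coefficients. Let $\Gamma$ be the fundamental solution of the Laplacian, with $\Delta\Gamma=\delta_0$, and let $\nu$ be the outward unit normal of $\Omega$. The double layer potential $\KK$ is the adjoint of the operator
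$$\KK^*\rho(X)={\rm p.v.}\int_{\partial\Omega}\nu(X)\cdot\nabla\Gamma(X-Y)\,\rho(Y)\,d\HH^{n-1}(Y),$$
which is bounded in $L^2(\partial\Omega)$ by \cite{CMM}. It is shown in \cite{EFV} that $\lambda I-\KK^*$ is invertible for every real $\lambda$ with $|\lambda|>1/2$. Kenig \cite[Problem 3.2.12]{Kenig} conjectured that, for connected $\partial\Omega$, the spectral radius of $\KK^*$ on the functions of mean zero is less than $1/2$. We prove that the theorem of \cite{EFV} cannot be extended to a single non-real value of $\lambda$.

\begin{theorem}\label{teo3}
Let $n\geq2$ and $\lambda\in\C\setminus\R$. There exists a bounded Lipschitz domain $\Omega\subset\R^n$ with connected boundary such that the range of $\lambda I-\KK^*$ has infinite codimension in $L^2(\partial\Omega)$. In particular, $\lambda$ is in the essential spectrum of $\KK^*$ and of $\KK$.
\end{theorem}

\begin{coro}
In every dimension $n\geq2$, the essential spectral radius of the double layer potential on $L^2(\partial\Omega)$ is unbounded over the class of bounded Lipschitz domains with connected boundary.
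\end{coro}

Kenig's conjecture holds for convex domains \cite{FSS}. Chandler-Wilde and Spence \cite{CS} showed that the essential norm of $\KK$ can be large, which says nothing about the spectrum. In \cite{CHPV} one can find a survey of the positive results, and numerical evidence for the conjecture on domains that are locally invariant under a dilation. We recall, but have not been able to verify, a recent announcement of a computer-assisted planar counterexample with essential spectral radius slightly above $1/2$. So we claim no priority for the mere failure of the conjecture.

The positive results in \cite{EFV} and \cite{ES} come from the Rellich identity, and so do our counterexamples. Replace a straight piece of the interface by a fine sawtooth, do the same on each of the new edges, and continue. The slope at a random point then performs a simple random walk. The Rellich identity says that a certain quadratic form $W$ in $\nabla u$ is a martingale, even if we condition on the whole sequence of slopes. When $W$ has a sign this gives an a priori estimate. When it has not, the mean of $|W|$ increases by a fixed factor after a fixed number of returns of the slope to $0$. Since the walk is recurrent, this gain can be repeated at will. Theorem \ref{teo1} uses the martingale given by $\log\partial f$ instead of $W$.

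The insertion of periodic patterns at widely separated scales is an old idea. It appears in Wolff's snowflakes \cite{Wolff}, and it is akin to David's lower bound for the Cauchy integral on Lipschitz graphs \cite{David}. Theorem \ref{teo1} should also be compared with Bishop's example \cite{Bishop} of a curve of dimension larger than $1$ with a bilipschitz conformal welding. In our case the Beltrami coefficient takes only two values, as close as we wish.

The paper is organized as follows. Section \ref{sec2} fixes the notation. In Section \ref{sec3} we study the sawtooth and introduce the random walk, and in Section \ref{sec4} we construct the Lipschitz graph used in all the examples. Theorem \ref{teo1} is proved in Section \ref{sec5}. Section \ref{sec6} contains the martingale argument for $W$, from which Theorems \ref{teo2} and \ref{teo3} are deduced in Sections \ref{sec7} and \ref{sec8}.

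\section{Preliminaries}\label{sec2}

We write $a\lesssim b$ if $a\leq Cb$, where $C$ may depend on the matrices $A_\pm$. Points of the plane are denoted by $X=(x,y)$, and $\D$ is the unit disc. The product $\xi\cdot\xi'$ is bilinear, also for complex vectors. Given two quantities $a_+,a_-$, we set $[a]=a_+-a_-$.

\subsection{Sobolev spaces}
For $0<\alpha<1$, we denote by $W^{\alpha,p}(\Omega)$ the Sobolev--Slobodeckij space, and $H^s=W^{s,2}$. Our statements are open in the smoothness index, so they also hold for the spaces used in \cite{CT}. We will use Hardy's inequality \cite[Section 1.4.4]{Grisvard}: if $\Omega$ is a bounded Lipschitz domain, $1<p<\infty$ and $0<\alpha<1/p$, then
\begin{equation}\label{eqhardy}
\int_\Omega\frac{|h|^p}{\dist(X,\partial\Omega)^{\alpha p}}\,dX\leq C\,\|h\|_{W^{\alpha,p}(\Omega)}^p.
\end{equation}

\subsection{The equation near a straight interface}\label{sub22}
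Until Section \ref{sec7} we work in the plane, in one of the following two settings.
\begin{itemize}
\item[(R)] $A_\pm$ are real, symmetric and positive definite, and solutions are real.
\item[(C)] $A_\pm=\kappa_\pm I$ with $\real\kappa_\pm>0$, and solutions are complex.
\end{itemize}
The Lax--Milgram theorem applies in both. The interface is the graph of a Lipschitz function $F$, with $\sigma=A_+$ above it and $\sigma=A_-$ below it. A solution is a function $u\in H^1_{loc}$ with $\dv(\sigma\nabla u)=0$. Its conjugate $v$ is defined locally by
$$\partial_xv=-(\sigma\nabla u)_2,\qquad \partial_yv=(\sigma\nabla u)_1.$$
Write $A_\pm=\left(\begin{smallmatrix}a_\pm&b_\pm\\ b_\pm&c_\pm\end{smallmatrix}\right)$. Set $d_\pm=(\det A_\pm)^{1/2}$ in case (R) and $d_\pm=\kappa_\pm$ in case (C). On each side, the pair $U=(u,v)$ satisfies $\partial_yU=M_\pm\,\partial_xU$, where, omitting the subscripts,
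\begin{equation}\label{eqM}
M=-\frac bc\,I+\frac dc\,J,\qquad J=\begin{pmatrix}0&-1/d\\ d&0\end{pmatrix}.
\end{equation}

Suppose that in some disc the interface is a diameter of slope $m$. Differentiating in the tangential direction, one sees that $u$ is smooth up to the interface from both sides. Moreover, in a smaller disc the one-sided derivatives of any positive order are bounded in terms of the $L^2$ norm of $\nabla u$. We call these bounds the \emph{local estimates}. The \emph{state} of $u$ at a point of the diameter is the vector
$$g=\frac{d}{dx}\,U(x,F(x)).$$
It belongs to $\R^2$ in case (R) and to $\C^2$ in case (C).

Given a line of slope $m$ and a vector $g$, there is a solution $\ell_g$, unique up to constants, which is affine on each side of the line and has state $g$. Its two gradients $G_\pm$ depend linearly on $g$, and $|G_\pm|\approx|g|$ with constants depending on $m$. We define
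$$W(m,g)=(A_+-A_-)\,G_+\cdot G_-.$$

For a fixed vector $e$, the Rellich field
$$S_e=(\sigma\nabla u\cdot\nabla u)\,e-2\,(e\cdot\nabla u)\,\sigma\nabla u$$
is divergence free on each side of the interface. Let $\nu$ be the upward unit normal. The transmission conditions read $G_+-G_-=j\nu$ for some scalar $j$, and $A_+G_+\cdot\nu=A_-G_-\cdot\nu=:\phi$. Thus $[AG\cdot G]=W+2j\phi$, and so
\begin{equation}\label{eqjump}
[S_e\cdot\nu]=(e\cdot\nu)\,W(m,g).
\end{equation}
For $m=0$ and $e=\nu$ we have $S_e\cdot\nu=\partial_xu\,\partial_yv+\partial_yu\,\partial_xv$. Hence, by \rf{eqM},
\begin{equation}\label{eqW0}
W(g):=W(0,g)=[d^2/c]\,g_1^2-2\,[b/c]\,g_1g_2-[1/c]\,g_2^2.
\end{equation}

\subsection{Periodic interfaces}\label{sub23}
A \emph{pattern} is a $2\pi$-periodic, continuous, piecewise affine function $P$ with $P(0)=0$. Placing it \emph{over the slope $m$} means considering the interface $y=mx+P(x)$. Let $\sigma$ be the corresponding coefficient, and $\sigma_0$ the one of the line $y=mx$. In this context ``periodic'' means invariant under the translation by $(2\pi,2\pi m)$.

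For each $g$, the Lax--Milgram theorem gives a solution
$$u_g=\ell_g+w_g$$
such that $w_g$ is periodic and $\nabla w_g$ is square integrable on a period strip. It is unique up to constants. Expanding in Fourier series, one sees that $\nabla w_g$ decays exponentially away from the line. The periodic field $\sigma\nabla u_g-\sigma_0\nabla\ell_g$ is divergence free and also decays exponentially. So it has no flux through a period of any line of slope $m$, and
\begin{equation}\label{eqstream}
\sigma\nabla w_g+(\sigma-\sigma_0)\nabla\ell_g=\nabla^\perp\omega_g
\end{equation}
for a periodic function $\omega_g$. We choose $w_g$ and $\omega_g$ linear in $g$. Their $L^2$ norms on unit discs are uniformly bounded for $|g|\leq1$.

If $x$ is not the abscissa of a vertex, we denote by $T_P(x)g$ the state of $u_g$ at the point of the interface with abscissa $x$. The matrix $T_P(x)$ is a smooth function of $x$ on each open edge.

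\section{Auxiliary lemmas}\label{sec3}

\subsection{The sawtooth}
Let $\Lambda$ be the pattern with $\Lambda(x)=|x|$ on $[-\pi,\pi]$. Place $\ve\Lambda$ over the slope $m$. The resulting interface has slope $m+\ve$ over $(0,\pi)$ and slope $m-\ve$ over $(-\pi,0)$. We denote its matrix $T_{\ve\Lambda}(x)$ by $T_m(x)$.

\begin{lemma}\label{lemrellich}
There is $\ve_0>0$ such that, for $0<\ve\leq\ve_0$, all $m\in\R$ and all $g$,
$$\frac1\pi\int_0^\pi W(m+\ve,T_m(x)g)\,dx=\frac1\pi\int_{-\pi}^0 W(m-\ve,T_m(x)g)\,dx=W(m,g),$$
and the integrals converge absolutely.
\end{lemma}

\begin{proof}
The directions of two consecutive edges differ by at most $2\ve$, whatever $m$ is. So a $(1+C\ve)$-bilipschitz change of variables straightens the interface near a vertex. It turns $\sigma$ into a coefficient at distance $\lesssim\ve$, in $L^\infty$, from the coefficient of a line. For the latter, the local estimates give
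$$\int_{B_r}|\nabla u|^2\lesssim (r/R)^2\int_{B_R}|\nabla u|^2,\qquad r<R,$$
uniformly in the direction of the line. By Campanato's perturbation argument \cite[Chapter III]{Giaquinta}, if $\ve$ is small then $\int_{B_r}|\nabla u_g|^2=O(r^{3/2})$ for the discs $B_r$ centered at the vertex. By the local estimates, $|\nabla u_g|=O(r^{-1/4})$ at distance $r$ from the vertex.

So we may apply the divergence theorem to $S_e$ in the part of a period strip above the interface, and in the part below it, with no contribution from the vertices. Since $\nabla w_g$ decays, the flux of $S_e$ through a period of the interface, computed from either side, is the same as for $\ell_g$ and the line. Now subtract the two fluxes and use \rf{eqjump}. If $W_+$ and $W_-$ are the two averages in the statement, the choices $e=(0,1)$ and $e=(1,0)$ give
$$W_++W_-=2\,W(m,g),\qquad (m+\ve)W_++(m-\ve)W_-=2m\,W(m,g).$$
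Thus $W_+=W_-=W(m,g)$.
\end{proof}

Next we compute $T_m$ to first order. The relevant matrix is
\begin{equation}\label{eqQ}
Q=(J_++J_-)^{-1}[M]=\frac1{d_++d_-}\begin{pmatrix}[d^2/c]&-[b/c]\\ d_+d_-[b/c]&d_+d_-[1/c]\end{pmatrix}.
\end{equation}

\begin{lemma}\label{lemexp}
Fix $x\in(0,\pi)$ and let $h=\frac2\pi\log\tan\frac x2$. As $\ve\to0$,
$$T_\ve(-x)\,T_0(x)=I+2\ve h\,Q+O(\ve^2).$$
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth compactly supported function which equals $1$ near $0$. Pull back the equation by $(x,y)\mapsto(x,\,y+mx+\ve\Lambda(x)\zeta(y))$. The interface becomes $y=0$, and the coefficients depend smoothly on $(m,\ve)$ in $L^\infty$. Near a point of an open edge they are constant on each side. By Lax--Milgram and the local estimates, $T_m(x)$ is a smooth function of $(m,\ve)$ near $(0,0)$, for each fixed $x\notin\pi\Z$. It equals $I$ when $\ve=0$.

Take $m=0$, and let $U$ be the pair formed by $u_g$ and its conjugate. Let $Z(x)$ be the derivative of $U(x,\ve\Lambda(x))$ with respect to $\ve$ at $\ve=0$. The derivative of $U$ with respect to $\ve$ is, on each half plane, a periodic solution of $\partial_yU=M_\pm\partial_xU$ with finite energy. Its boundary values are $Z-\Lambda M_\pm g$.

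A Fourier mode $e^{i\xi x}U_0$, with $\xi\neq0$, extends to a decaying solution in the upper half plane if and only if $J_+U_0=i\sgn(\xi)\,U_0$. For the lower half plane the condition is $J_-U_0=-i\sgn(\xi)\,U_0$. Let $H$ be the periodic Hilbert transform, with multiplier $-i\sgn\xi$. Then, modulo constants,
$$J_\pm(Z-\Lambda M_\pm g)=\mp H(Z-\Lambda M_\pm g).$$
Adding these two equations and differentiating in $x$, we get
$$Z'=\Lambda'\,Rg+(H\Lambda')\,Qg,\qquad R=(J_++J_-)^{-1}(J_+M_++J_-M_-).$$
Since $H\Lambda'(x)=\frac2\pi\log|\tan\frac x2|$, it follows that
$$T_0(x)=I+\ve(R+hQ)+O(\ve^2),\qquad T_\ve(-x)=I+\ve(-R+hQ)+O(\ve^2).\qedhere$$
\end{proof}

\subsection{Inserting a pattern in an edge}
Consider a polygonal interface with coefficient $\sigma$, and a solution $u$. We allow two situations: either $u$ is defined in a disc, or the interface is periodic and $u$ is one of the solutions of Subsection \ref{sub23}. Let $\mathcal I=[x_0,x_1]$ be an interval over which the interface is a segment of slope $m$, compactly contained in an edge and in the domain of $u$. Let $X_0$ be the left endpoint of this segment, and $g(x)$ the state of $u$ on it.

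Let $P$ be a pattern, with solutions $u_g$ over the slope $m$. For $N$ such that $N(x_1-x_0)\in2\pi\Z$, we \emph{insert} $P$ by adding $N^{-1}P(N(x-x_0))$ to the graph function on $\mathcal I$ (and on its translates, in the periodic situation). Call $\sigma_N$ the new coefficient. Let $u_N$ be the solution for $\sigma_N$ such that $u_N-u$ has zero boundary values or, respectively, is periodic with finite energy. Finally, for a fixed constant $C_0$, let $V_N$ be the set of points with abscissa in $\mathcal I$ at distance at most $C_0/N$ from the segment.

\begin{lemma}\label{leminsert}
In this situation,
\begin{equation}\label{eqinsert}
\lim_{N\to\infty}N\int_{V_N}\bigl|\nabla u_N(X)-(\nabla u_{g(x)})(N(X-X_0))\bigr|^2\,dX=0.
\end{equation}
The convergence is uniform for $\nabla u$ bounded in $L^2$ of a fixed neighborhood of the segment. The same holds if patterns are inserted in finitely many disjoint segments at once. It also holds if the two phases are further exchanged on a subset of $V_N$ of area $o(1/N)$ on which the functions $(\nabla u_g)(N(X-X_0))$, $|g|\leq1$, are uniformly bounded.
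\end{lemma}

\begin{proof}
This is the usual corrector argument from homogenization. Assume $X_0=0$ and fix $\theta>0$. Take a smooth function $0\leq\psi\leq1$ supported in a small neighborhood of the segment and over the interior of $\mathcal I$. We ask that $\psi=1$ near the part of the segment over $[x_0+\theta,x_1-\theta]$. Set
$$\widetilde w(X)=N^{-1}\psi(X)\,w_{g(x)}(NX).$$
Below, $O(1/N)$ stands for a vector field with $L^2$ norm at most $C/N$, where $C$ may depend on $\psi$. Since $g$ is smooth,
$$\nabla\widetilde w=\psi\,(\nabla w_{g(x)})(NX)+O(1/N).$$
On $V_N$, and on the support of $\sigma_N-\sigma$, the local estimates give $|\nabla u-\nabla\ell_{g(x)}|\leq C/N$. So, by \rf{eqstream},
\begin{align*}
\sigma_N\nabla\widetilde w+(\sigma_N-\sigma)\nabla u
&=\nabla^\perp\bigl(N^{-1}\psi\,\omega_{g(x)}(NX)\bigr)\\
&\quad+(1-\psi)(\sigma_N-\sigma)\nabla u+O(1/N).
\end{align*}
The first term on the right is divergence free. The square of the $L^2$ norm of the second is at most $C\theta/N$, with $C$ independent of $\theta$. On the other hand, the field $\sigma_N\nabla(u_N-u)+(\sigma_N-\sigma)\nabla u$ is divergence free. By coercivity,
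$$\limsup_{N\to\infty}N\,\|\nabla(u_N-u-\widetilde w)\|_2^2\leq C\theta.$$
The part of $V_N$ where $\psi\neq1$ contributes at most $C\theta$ more to the limit in \rf{eqinsert}. Letting $\theta\to0$, we obtain \rf{eqinsert}.

For several segments one adds the correctors. The further modification of $\sigma_N$ produces one more error term, bounded by $C|\nabla u+\nabla\widetilde w|$ on the modified set. The square of its $L^2$ norm is $o(1/N)$.
\end{proof}

\subsection{The random walk}\label{sub33}
Fix $0<\ve\leq\ve_0$. Let $x_1,x_2,\ldots$ be independent random variables, uniformly distributed in $(-\pi,\pi)$. Given $m_0$, define $\Pi_0=I$ and
$$m_j=m_{j-1}+\ve\sgn x_j,\qquad \Pi_j=T_{m_{j-1}}(x_j)\,\Pi_{j-1}.$$
Unless otherwise stated, $m_0=0$. Then $(m_j)$ is the simple random walk on $\ve\Z$. It is recurrent, and we denote by $\tau_1<\tau_2<\cdots$ the successive times at which it returns to $0$.

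Let $q\in\{1,2\}$. We say that the pair $(A_+,A_-)$ is \emph{$q$-expanding} if, for some $0<\ve\leq\ve_0$,
$$\sup_j\ \inf_{|g|=1}\ \E\,|\Pi_{\tau_j}g|^q=\infty.$$

\begin{lemma}\label{lempattern}
Suppose that $(A_+,A_-)$ is $q$-expanding. Then there are a pattern $P$, placed over the slope $0$, and a finite union $E\subset(0,2\pi)$ of compact intervals, lying under open horizontal edges of $P$, such that
\begin{equation}\label{eqpattern}
\frac1{2\pi}\int_E|T_P(x)g|^q\,dx\geq400\,|g|^q\qquad\mbox{for all $g$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $m_0$ be arbitrary, and let $\tau\leq n$ be a stopping time for the filtration of $(m_j)$. We claim that the law of $(m_\tau,\Pi_\tau)$ is a weak limit of the laws of
$$(m_0+P'(x),\,T_P(x)),\qquad\mbox{$x$ uniform in $(0,2\pi)$,}$$
for a sequence of patterns $P$ over the slope $m_0$ with $P'\in\ve\Z$.

We argue by induction on $n$. If $\tau=0$, take $P=0$. Otherwise $\tau\geq1$. Conditionally on $m_1=m_0\pm\ve$, the time $\tau-1$ is a stopping time, bounded by $n-1$, for the walk started at $m_0\pm\ve$. Let $P_\pm$ be patterns over these slopes which approximate the corresponding laws. Insert $P_+$ and $P_-$ in two segments of equal horizontal length which almost exhaust the two edges of $\ve\Lambda$. The result is a pattern $P_N$ over the slope $m_0$.

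Apply \rf{eqinsert} and then the local estimates in each small period, away from its vertices. We find that, on each of the two segments,
$$T_{P_N}(x)-T_{P_\pm}(N(x-x_0))\,T_{m_0}(x)\to0\quad\mbox{in measure, as $N\to\infty$,}$$
where $x_0$ is the left endpoint of the segment. The variables $x$ and $N(x-x_0)$ mod $2\pi$ are asymptotically independent, and the second is uniformly distributed. The claim follows.

Now let $m_0=0$, and take $j$ such that $\E|\Pi_{\tau_j}g|^q>500$ for all unit vectors $g$. By monotone convergence and the compactness of the unit sphere, there is $n$ such that
$$\E\bigl(\min(|\Pi_{\tau_j}g|^q,n)\,;\ \tau_j\leq n\bigr)>500\qquad\mbox{for all $|g|=1$.}$$
Apply the claim to $\tau=\min(\tau_j,n)$. The truncated functions are bounded and equicontinuous in $g$. So some pattern $P$ satisfies
$$\frac1{2\pi}\int_{\{P'=0\}}\min(|T_P(x)g|^q,n)\,dx>450\qquad\mbox{for all $|g|=1$.}$$
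It remains to remove a small neighborhood of the vertices and of $\{0,2\pi\}$.
\end{proof}

\section{A self-similar Lipschitz graph}\label{sec4}

Given a disc $D$, let $\ell_g$ be the piecewise affine solution associated with its horizontal diameter. We say that a function $u$ is \emph{$\eta$-linear in $D$, with state $g\neq0$}, if
$$\frac1{|D|}\int_D|\nabla u-\nabla\ell_g|^2\,dX\leq\eta^2|g|^2.$$

\begin{lemma}\label{lemself}
Suppose that $(A_+,A_-)$ is $q$-expanding, and let $\eta>0$ be small enough. There exist a Lipschitz function $F$ supported in $[-\frac14,\frac14]$, with $\|F\|_\infty$ as small as we wish, and a family of at least two disjoint discs $D_j\subset\frac12\D$ of equal radius $r$, with $\sum_jr\leq\frac14$, such that:
\begin{itemize}
\item[(a)] The homothety from $\D$ onto $D_j$ maps the part of the graph of $F$ in $\D$ onto the part in $D_j$.
\item[(b)] Let $u$ be a solution in $\D$ for the graph of $F$, and suppose that it is $\eta$-linear in $\D$ with state $g$. Then $u$ is $\eta$-linear, with states $g_j$, in the discs of some subfamily, and for this subfamily
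$$\sum_jr\,|g_j|^q\geq2\,|g|^q.$$
\end{itemize}
\end{lemma}

\begin{proof}
Take $P$ and $E$ from Lemma \ref{lempattern}. For a small $\rho>0$, choose points $\xi_i\in E$ which are $2\rho$-separated and equally spaced in each component of $E$. Consider the open discs of radius $\rho$ centered at $(\xi_i,P(\xi_i))$. If $\rho$ is small, they are disjoint and meet the graph of $P$ only in their horizontal diameters. Comparing \rf{eqpattern} with a Riemann sum, we get
\begin{equation}\label{eqriem}
\sum_i\rho\,|T_P(\xi_i)g|^q\ge400\,|g|^q\qquad\mbox{for all $g$.}
\end{equation}
Taking $\rho$ smaller, the local estimates also give
\begin{equation}\label{eqnearlin}
|\nabla u_g-\nabla\ell_{T_P(\xi_i)g}|\leq\tfrac18\,\eta\,|g|\qquad\mbox{in the $i$-th disc.}
\end{equation}

Let $N\in4\pi\Z$ be large, and insert $P$ in the real axis over $\mathcal I=[-\frac14,\frac14]$. Call $F_0$ the resulting function. There are $N/(4\pi)$ periods. The rescaled copies of the discs above, in all these periods, form the family $D_j$. They have radius $r=\rho/N$, and we denote by $t_j$ the abscissas of their centers. Define $F$ by
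$$F(x)=F_0(x)+\sum_jr\,F\Bigl(\frac{x-t_j}r\Bigr).$$
This equation is solved by iteration. The terms of the sum are supported in disjoint intervals on which $F_0$ is constant. Hence $\|F'\|_\infty\leq\|P'\|_\infty$ and $\|F\|_\infty\leq2\|P\|_\infty/N$, and (a) holds. The region between the graphs of $F$ and $F_0$ is contained in $\bigcup_jD_j$ and has area $O(N^{-2})$.

To prove (b), assume $|g|=1$. Let $u^0$ be the solution in $\D$ for the horizontal interface which has the same boundary values as $u$. By coercivity,
$$\|\nabla(u^0-\ell_g)\|_{L^2(\D)}\lesssim\|\nabla(u-\ell_g)\|_{L^2(\D)}\lesssim\eta.$$
So, if $\eta$ is small in terms of $A_\pm$, the state $g^0(x)$ of $u^0$ satisfies $\frac12\leq|g^0|\leq2$ on $\mathcal I$, and its derivative is bounded there. Lemma \ref{leminsert} applies to $u^0$, with $u$ in the role of $u_N$. Let
$$e_j=\frac1{|D_j|}\int_{D_j}\bigl|\nabla u(X)-(\nabla u_{g^0(x)})(N(X-X_0))\bigr|^2\,dX.$$
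Then \rf{eqinsert} says that $\sum_jr\,e_j\to0$ as $N\to\infty$, uniformly in $u$.

Suppose that $D_j$ is the copy of the $i$-th disc in the period which starts at $x'$. Set $g_j=T_P(\xi_i)\,g^0(x')$. These vectors are bounded independently of $N$. By \rf{eqriem},
$$\sum_jr\,|g_j|^q\geq\frac N{4\pi}\cdot\frac{400}N\cdot\frac14>7.$$
Discard the discs with $|g_j|<1$; their contribution to this sum is at most $\frac14$. Discard also those with $e_j>\eta^2/4$; their contribution tends to $0$ as $N\to\infty$. By \rf{eqnearlin}, if $N$ is large then $u$ is $\eta$-linear with state $g_j$ in each of the remaining discs.
\end{proof}

From now on we take $\|F\|_\infty\leq1/10$, and we set $\Omega_F=\{y>F(x)\}$. Let $u$ be as in (b). By (a), the lemma can be applied again in each disc of the subfamily, and so on. We obtain families $\TT_n$ of disjoint discs of radius $r^n$, each one contained in a disc of $\TT_{n-1}$, where $\TT_0=\{\D\}$. In every $D\in\TT_n$ the function $u$ is $\eta$-linear with some state $g_D$, and
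\begin{equation}\label{eqtree}
\sum_{D'\in\TT_{n+1}:\,D'\subset D}r^{n+1}|g_{D'}|^q\geq2\,r^n|g_D|^q.
\end{equation}

\begin{lemma}\label{lemweight}
Let $\delta=\dfrac{\log2}{q\log(1/r)}$. If $u$ is as in Lemma \ref{lemself}(b), $p\geq q$ and $\alpha>\max(0,1/p-\delta)$, then
$$\int_{\Omega_F\cap\frac12\D}\frac{|\nabla u|^p}{\dist(X,\partial\Omega_F)^{\alpha p}}\,dX=\infty.$$
\end{lemma}

\begin{proof}
Let $D\in\TT_n$, with $n\geq1$. The points of $D$ at height more than $r^n/2$ above its center lie in $\Omega_F$, at distance at most $2r^n$ from the boundary. Since $\eta$ is small, the mean of $|\nabla u|$ over these points is $\gtrsim|g_D|$. So the integral is at least a constant multiple of
$$r^{n(1-\alpha p)}\sum_{D\in\TT_n}r^n|g_D|^p.$$
We have $\sum_{D\in\TT_n}r^n\leq1$. By \rf{eqtree} and H\"older's inequality, the last expression is at least $r^{n(1-\alpha p)}\,2^{np/q}\,|g|^p$. This tends to infinity with $n$.
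\end{proof}

Solutions of this kind exist. Indeed, let $u$ be the solution in $\D$ with the boundary values of $\ell_g$. By coercivity,
\begin{equation}\label{eqstart}
\|\nabla(u-\ell_g)\|_{L^2(\D)}^2\lesssim\|F\|_\infty\,|g|^2,
\end{equation}
and so $u$ is $\eta$-linear if $\|F\|_\infty$ is small enough.

Note also that the integral in Lemma \ref{lemweight} would be finite for all $\alpha<1/p$ if the nontangential maximal function of $\nabla u$ were locally in $L^p$. This will justify the remarks made after Theorem \ref{teo2}.

\section{Proof of Theorem \ref{teo1}}\label{sec5}

A rotation of the domain changes the argument of $k$ at will, so we may assume that $0<k<1$. Set $K=(1+k)/(1-k)$. A solution of \rf{eqbelt} is a holomorphic function of $\zeta_+=Kx+iy$ in $\Omega$, and of $\zeta_-=x+iy$ outside $\overline\Omega$. Equivalently, $f=u+iv$, where $u$ is a solution and $v$ is its conjugate, for
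\begin{equation}\label{eqAbelt}
A_+=\begin{pmatrix}1/K&0\\0&K\end{pmatrix},\qquad A_-=I.
\end{equation}
We identify the states with complex numbers. The equation is $\C$-linear, so $T_m(x)$ and $\Pi_j$ are complex scalars. By \rf{eqQ}, $Q=\frac12(K^{-1}-1)I$.

\begin{lemma}\label{lembelt}
The pair \rf{eqAbelt} is $1$-expanding.
\end{lemma}

\begin{proof}
Consider the sawtooth over the slope $m$, and the solution $f=u_1+iv_1$ given by Subsection \ref{sub23} for the state $g=1$. It is quasiregular, and it differs by a bounded function from a piecewise linear homeomorphism. So it is proper and has degree one, and thus it is a homeomorphism.

Let $\vphi_\pm=df/d\zeta_\pm$ on each side of the interface. Near a point of an open edge, $f$ becomes holomorphic and injective after a piecewise linear change of variables. Hence $\vphi_\pm$ do not vanish, even on the open edges. By Koebe's distortion theorem, $|\log\vphi_\pm|=O(\log(1/t))$ at a small distance $t$ from a vertex. On an edge of slope $m'$, the state is
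$$\vphi_-\,(1+im')=\vphi_+\,(K+im').$$

The functions $\vphi_\pm$ are periodic, and they converge exponentially to nonzero limits $\vphi_\pm^\infty$ away from the interface. So their logarithms are periodic as well. Set
$$l(m)=\log(1+im)-\log(K+im),$$
with principal logarithms, and choose the branches so that $\log\vphi_+^\infty=\log\vphi_-^\infty+l(m)$. Then
$$\log\vphi_+=\log\vphi_-+l(m')\qquad\mbox{on each edge of slope $m'=m\pm\ve$.}$$
Indeed, the difference of the two sides lies in $2\pi i\Z$, depends continuously on $\ve$, and vanishes for $\ve=0$. By Cauchy's theorem,
\begin{align*}
\frac1{2\pi}\int_{-\pi}^\pi(1+im')\log\vphi_-\,dx&=(1+im)\log\vphi_-^\infty,\\
\frac1{2\pi}\int_{-\pi}^\pi(K+im')\log\vphi_+\,dx&=(K+im)\log\vphi_+^\infty,
\end{align*}
where the integrals are taken along the interface.

Now consider the random walk. Put $Y_0=0$. Let $Y_j-Y_{j-1}$ be the value of $\log\vphi_--\log\vphi_-^\infty$ at $x_j$, for the sawtooth over the slope $m_{j-1}$. Then $\Pi_j=(1+im_j)\,e^{Y_j}$. Since $(m_j)$ is a martingale, the two identities above say that
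$$(1+im_j)\,Y_j\qquad\mbox{and}\qquad(K+im_j)\,(Y_j+l(m_j))$$
are martingales. Subtracting them, we see that
$$Y_j+\Psi(m_j),\qquad\mbox{with}\quad\Psi(m)=\frac{(K+im)\,l(m)}{K-1},$$
is a martingale too. The function $\Psi$ is bounded on $\R$, because $l(m)=O(1/|m|)$.

Let $L\in\ve\Z$ be large, and let $\tau$ be the first time $j\geq1$ such that $m_j\in\{0,L,-L\}$. The probability that $m_\tau\neq0$ is $\ve/L$. The time $\tau$ has exponential tails, and only finitely many slopes occur before it. So the optional stopping theorem applies. Condition on $x_1$, and let $a$ and $b$ be the conditional expectations of $Y_\tau\chi_{\{m_\tau=0\}}$ and $Y_\tau\chi_{\{m_\tau\neq0\}}$. Given $x_1$, the walk can exit only at $0$ or at $L\sgn x_1$. Thus
\begin{align*}
a+b&=Y_1+\Psi(m_1)-\Psi(0)+O(1/L),\\
a+b+iL\,b\,\sgn x_1&=(1+im_1)\,Y_1.
\end{align*}
It follows that $b=O((1+|Y_1|)/L)$. Since $\E(Y_1+\Psi(m_1))=\Psi(0)$, we conclude that
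$$\E(Y_\tau\,;\ m_\tau=0)=O(1/L).$$

Let $\gamma(t)=e^t-1-t$, which is positive for $t\neq0$. On the event $\{m_\tau=0\}$ we have $\tau=\tau_1$ and $|\Pi_\tau|=1+\real Y_\tau+\gamma(\real Y_\tau)$. This event contains $\{m_2=0\}$. Letting $L\to\infty$, we obtain
$$\E|\Pi_{\tau_1}|\geq1+\E\bigl(\gamma(\log|\Pi_2|)\,;\ m_2=0\bigr).$$
Since $Q$ is a nonzero real scalar, Lemma \ref{lemexp} shows that, for small $\ve$, we have $|\Pi_2|\neq1$ for some $x_1>0>x_2$. By continuity the same holds on an open set, and so $\E|\Pi_{\tau_1}|>1$. The excursions of the walk are independent and identically distributed. Therefore $\E|\Pi_{\tau_j}|=(\E|\Pi_{\tau_1}|)^j\to\infty$.
\end{proof}

\subsection{The domain}
Take $F$ from Lemma \ref{lemself}, with $q=1$. Let $\Omega^0=(-1,1)\times(0,2)$, and let $f^0$ be its principal solution. As in the proof above, the state $g$ of $f^0$ at the origin is nonzero. For a small $t>0$, set
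$$\Omega=\{(x,y):\ |x|<1,\ tF(x/t)<y<2\}.$$
This is a bounded Lipschitz domain. Its principal solution $f$ satisfies
$$(\bar\partial-k\chi_\Omega\partial)(f-f^0)=k(\chi_\Omega-\chi_{\Omega^0})\,\partial f^0.$$
As $B$ is an isometry of $L^2$, for small $t$ we get
$$\|\nabla(f-f^0)\|_{L^2(\C)}^2\lesssim t^2\,\|F\|_\infty\,|g|^2.$$
Hence $u=\real f$ is $\eta$-linear in $t\D$ if $\|F\|_\infty$ and $t$ are small enough. We rescale so that $t\D$ becomes $\D$, and apply the results of Section \ref{sec4}.

We have $|\nabla u|\approx|\partial f|$. So Lemma \ref{lemweight} and \rf{eqhardy} show that $\partial f\notin W^{\alpha,p}(\Omega)$ for $\max(0,1/p-\delta)<\alpha<1/p$. The same follows for all larger $\alpha$.

\subsection{The dimension of $f(\partial\Omega)$}
Let $\mu(\D)=1$. Distribute the mass of each $D\in\TT_n$ among the discs $D'\in\TT_{n+1}$ contained in it, proportionally to $|g_{D'}|$. This defines a probability measure $\mu$ on $\partial\Omega$. Below, the constants may depend on $f$ and $r$. By \rf{eqtree},
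$$\mu(D)\lesssim2^{-n}\,r^n|g_D|\lesssim2^{-n}\diam f(D)\qquad\mbox{for $D\in\TT_n$.}$$
The second estimate follows from the $\eta$-linearity of $u$ and Poincar\'e's inequality. Since $f^{-1}$ is locally H\"older continuous with exponent $1/K$, we have $\diam f(D)\gtrsim r^{nK}$. Therefore,
$$\mu(D)\lesssim(\diam f(D))^{1+\delta/K}.$$

Let $\Delta$ be a disc of small radius $s$. Consider the maximal discs $D\in\bigcup_n\TT_n$ such that $\diam f(D)\leq s$ and $f(D)$ meets $\Delta$. They are disjoint, and they cover $\mu$-almost all of $f^{-1}(\Delta)$. By maximality and the quasisymmetry of $f$ (see \cite[Chapter 3]{AIM}), each $f(D)$ contains a disc of radius $\gtrsim s$. So there are boundedly many of them, and
$$\mu(f^{-1}(\Delta))\lesssim s^{1+\delta/K}.$$
By the mass distribution principle, $\dim_Hf(\partial\Omega)\geq1+\delta/K$.
\fiproof

\section{Preliminary lemmas for Theorems \ref{teo2} and \ref{teo3}}\label{sec6}

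By a \emph{ray} we mean a set $\{tz:t\geq0\}$, with $z\in\C\setminus\{0\}$. Recall that $W(g)$ and $Q$ are given by \rf{eqW0} and \rf{eqQ}.

\begin{lemma}\label{lemgain}
Suppose that, for every state $g\neq0$, the set $\{W(e^{sQ}g):s\in\R\}$ is not contained in any ray. Then $(A_+,A_-)$ is $2$-expanding.
\end{lemma}

\begin{proof}
By compactness, there are $S,\theta>0$ with the following property. For each unit vector $g$ there exist $s_1,s_2\in[-S,S]$ such that no ray meets both discs of radius $\theta$ centered at $W(e^{s_1Q}g)$ and $W(e^{s_2Q}g)$.

Choose $x^\pm\in(0,\pi)$ with $\frac2\pi\log\tan\frac{x^\pm}2=\pm\frac12$, and let $n=\lceil S/\ve\rceil$. If the variables $x_1,x_2,\ldots$ take alternately the values $x^\pm$ and $-x^\pm$, then Lemma \ref{lemexp} gives
$$\Pi_{2j}=\bigl(I\pm\ve Q+O(\ve^2)\bigr)^j=e^{\pm j\ve Q}+O(\ve),\qquad0\leq j\leq n.$$
Let $\mathcal Z$ be the event that $(m_0,\ldots,m_{2n})=(0,\ve,0,\ve,\ldots,0)$. We fix $\ve$ so small that, for every unit vector $g$, the values taken on $\mathcal Z$ by $W(\Pi_{2j}g)$, $0\leq j\leq n$, do not all lie in one ray.

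Write $W_j=W(m_j,\Pi_jg)$. Conditionally on the slopes $m_1,m_2,\ldots$, the variables $x_j$ are independent, and each is uniformly distributed in $(0,\pi)$ or in $(-\pi,0)$. So Lemma \ref{lemrellich} says that $(W_j)$ is a martingale \emph{conditionally on the whole sequence of slopes}. In particular,
\begin{equation}\label{eqjensen}
\E\bigl(|W_{\tau_n}|\ \big|\ m_1,m_2,\ldots\bigr)\geq|W(g)|\qquad\mbox{almost surely.}
\end{equation}

We claim that the inequality is strict on $\mathcal Z$, where $\tau_n=2n$. Otherwise, since $|W_j|$ is a submartingale, we would have
$$\E(|W_j|\mid\mathcal Z)=|W(g)|=|\E(W_j\mid\mathcal Z)|\qquad\mbox{for all $j\leq2n$.}$$
Then, almost surely on $\mathcal Z$, all the $W_j$ would lie in the ray through $W(g)$, or would vanish if $W(g)=0$. By continuity this would hold for every choice of the points $x_j$ in the open edges, which contradicts the choice of $\ve$.

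By Fatou's lemma, $\E(|W_{2n}|\mid\mathcal Z)-|W(g)|$ is a lower semicontinuous function of $g$. So it has a positive minimum on the unit sphere. The event $\mathcal Z$ has positive probability. Using \rf{eqjensen} on its complement, we find $c_1>0$ such that
$$\E\,|W(\Pi_{\tau_n}g)|\geq|W(g)|+c_1|g|^2\qquad\mbox{for all $g$.}$$
Since $|W(g)|\lesssim|g|^2$, the right side is at least $(1+c_2)|W(g)|$ for some $c_2>0$. By the strong Markov property,
$$\E\,|\Pi_{\tau_{jn}}g|^2\gtrsim\E\,|W(\Pi_{\tau_{jn}}g)|\geq c_1(1+c_2)^{j-1}|g|^2.\qedhere$$
\end{proof}

\begin{lemma}\label{lemreal}
In case (R), suppose that $\det(A_+-A_-)<0$. Then, after a linear change of variables and the multiplication of $\sigma$ by a positive constant, $(A_+,A_-)$ is $2$-expanding.
\end{lemma}

\begin{proof}
We may assume that $A_-=I$. The number $d=(\det A_+)^{1/2}$ lies between the eigenvalues of $A_+$. So, after a rotation, $c_+=d$. Writing $b=b_+$, we then have $a_+=d+b^2/d$, and
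$$\det(A_+-I)=(d-1)^2-b^2/d<0.$$
By \rf{eqQ} and \rf{eqW0},
$$Q=\frac1{d+1}\begin{pmatrix}d-1&-b/d\\ b&1-d\end{pmatrix},\qquad
W(g)=(d-1)\,g_1^2-\frac{2b}d\,g_1g_2+\frac{d-1}d\,g_2^2.$$
The matrix $Q$ has zero trace and determinant $-\det(A_+-I)/(d+1)^2>0$. So, for $g\in\R^2\setminus\{0\}$, the orbit $e^{sQ}g$ is an ellipse centered at the origin. The quadratic form $W$ has determinant $\det(A_+-I)/d<0$. Hence it takes both signs on this ellipse, and Lemma \ref{lemgain} applies.
\end{proof}

\begin{lemma}\label{lemcomplex}
In case (C), if $\kappa_+/\kappa_-\notin\R$, then $(A_+,A_-)$ is $2$-expanding.
\end{lemma}

\begin{proof}
Let $t=(\kappa_+-\kappa_-)/(\kappa_++\kappa_-)$, which is not real. By \rf{eqQ}, $Q$ is the diagonal matrix with entries $t$ and $-t$. By \rf{eqW0},
$$W(e^{sQ}g)=(\kappa_+-\kappa_-)\Bigl(e^{2ts}g_1^2+\frac{e^{-2ts}g_2^2}{\kappa_+\kappa_-}\Bigr).$$
Suppose that these values lie in a ray, for some $g\neq0$. Then there is $(z_1,z_2)\neq(0,0)$ such that
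$$z_1e^{2ts}+z_2e^{-2ts}\geq0\qquad\mbox{for all $s\in\R$.}$$
If $\real t\neq0$, the four numbers $\pm t,\pm\bar t$ are distinct, and so this function cannot equal its conjugate. If $\real t=0$, the function is periodic with mean zero and does not vanish identically, so it cannot be non-negative. Thus Lemma \ref{lemgain} applies.
\end{proof}

\section{Proof of Theorem \ref{teo2}}\label{sec7}

\subsection{Proof of (b)}
The quadratic form $A_+-A_-$ is indefinite on some plane. So we can choose linear coordinates in which the upper left $2\times2$ blocks of $A_\pm$ have an indefinite difference. By Lemma \ref{lemreal}, we may also assume that these blocks form a $2$-expanding pair. Linear changes of variables preserve Lipschitz domains and Sobolev spaces.

Take $F$ from Lemma \ref{lemself}, with $q=2$, and set
\begin{equation}\label{eqdomain}
\Omega=\{(x,y):\ |x|<2,\ F(x)<y<2\}\times(-2,2)^{n-2}.
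\end{equation}
This is a bounded Lipschitz domain with connected boundary. Let $u$ be the planar solution in \rf{eqstart}, regarded as a function in $V=\D\times(-1,1)^{n-2}$. Both $u$ and $\sigma$ depend only on the first two variables in $V$. Hence $u$ solves \rf{eqtrans} there.

Let $\psi\in C_c^\infty(V)$ be equal to $1$ on $\frac12\D\times(-\frac12,\frac12)^{n-2}$. By Lemma \ref{lemweight} with $p=2$ and by \rf{eqhardy}, we have $\psi u\notin H^{1+\alpha}(\Omega)$ for $\max(0,\frac12-\delta)<\alpha<\frac12$.

\subsection{Proof of (a)}
For completeness, we recall the argument of \cite{Savare}. It suffices to work in a small ball centered on $\partial\Omega$, in which $\Omega$ is the region above a Lipschitz graph. Since $A_+-A_-$ is semidefinite, there is an open cone of vectors $h$ such that $\sigma(\cdot-h)\leq\sigma$ as quadratic forms, in this ball and for small $|h|$.

Let $0\leq\psi\leq1$ be a smooth function supported in the ball. Set $u_h=u(\cdot+h)$ and $\widetilde u=u+\psi(u_h-u)$. Denote by $\mathcal E(u)$ the integral of $\sigma\nabla u\cdot\nabla u$ over the ball. We have $\|u_h-u\|_2=O(|h|)$ on the support of $\psi$. So, by convexity and a change of variables,
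\begin{align*}
\mathcal E(\widetilde u)&\leq\int\psi\,\sigma\nabla u_h\cdot\nabla u_h+\int(1-\psi)\,\sigma\nabla u\cdot\nabla u+C|h|\\
&\leq\mathcal E(u)+C'|h|.
\end{align*}
Since $u$ is a solution, $\mathcal E(\widetilde u)-\mathcal E(u)=\mathcal E(\widetilde u-u)$. Therefore,
$$\|\psi(\nabla u_h-\nabla u)\|_2=O(|h|^{1/2}).$$
This holds for $h$ in an open cone, and hence in all directions. It follows that $\nabla u\in H^\alpha_{loc}$ for every $\alpha<1/2$.
\fiproof

\section{Proof of Theorem \ref{teo3}}\label{sec8}

Define $\kappa$ by $\lambda=\dfrac{\kappa+1}{2(\kappa-1)}$, so that $\kappa\notin\R$. Let $\sigma=\kappa$ in $\Omega$ and $\sigma=1$ outside. After multiplying $\sigma$ by a unimodular constant we are in case (C), and by Lemma \ref{lemcomplex} the pair is $2$-expanding. Take $F$ from Lemma \ref{lemself}, and define $\Omega$ by \rf{eqdomain}.

Write $dS$ for the surface measure on $\partial\Omega$. For $\rho\in L^2(\partial\Omega)$, let $\mathcal S\rho=\Gamma*(\rho\,dS)$ be the single layer potential. Its normal derivatives from outside and from inside are $(\frac12I+\KK^*)\rho$ and $(-\frac12I+\KK^*)\rho$, respectively \cite{Verchota}. So
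\begin{equation}\label{eqsingle}
\dv(\sigma\nabla\mathcal S\rho)=(\kappa-1)\,(\lambda I-\KK^*)\rho\,dS.
\end{equation}
By the trace theorem and duality, $\rho\,dS\in H^{s-2}(\R^n)$ for all $s<3/2$. Thus $\mathcal S\rho\in H^s_{loc}(\R^n)$ for all $s<3/2$.

By Lemma \ref{lemself}(a), there are infinitely many disjoint discs in which the graph of $F$ is a rescaled copy of its part in $\D$. In each of them we repeat the construction in the proof of Theorem \ref{teo2}(b). We obtain some $s_0<3/2$ and functions $v_i=\psi_iu_i$, $i\geq1$, with disjoint compact supports, such that $u_i$ solves \rf{eqtrans} near the support of $\psi_i$ and $v_i\notin H^{s_0}(\Omega)$. No nontrivial finite linear combination of the $v_i$ belongs to $H^{s_0}(\Omega)$.

The function $u_i$ is locally in $H^1$, and so its trace is locally in $L^2(\partial\Omega)$. Hence
$$\dv(\sigma\nabla v_i)=\sigma\nabla u_i\cdot\nabla\psi_i+\dv(\sigma u_i\nabla\psi_i)=\phi_i+h_i\,dS,$$
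where $\phi_i\in L^2(\R^n)$ has compact support and $h_i\in L^2(\partial\Omega)$. Let $N_i=\Gamma*(\phi_i/\sigma)$, which belongs to $H^2_{loc}(\R^n)$. Then
$$\dv\bigl(\sigma\nabla(v_i-N_i)\bigr)=\widetilde h_i\,dS,\qquad\widetilde h_i=h_i+(\kappa-1)\,\partial_\nu N_i\in L^2(\partial\Omega).$$

Suppose that the range of $\lambda I-\KK^*$ has finite codimension. Then there are finitely many coefficients $z_i$, not all zero, and $\rho\in L^2(\partial\Omega)$ such that
$$\sum_iz_i\widetilde h_i=(\kappa-1)(\lambda I-\KK^*)\rho.$$
By \rf{eqsingle}, the function
$$w=\sum_iz_i(v_i-N_i)-\mathcal S\rho$$
solves $\dv(\sigma\nabla w)=0$ in $\R^n$. Near infinity it is harmonic, and it equals $z\,\Gamma(X)+O(|X|^{1-n})$ for some constant $z$. Its flux through large spheres vanishes, so $z=0$. Integrating by parts, we get $\int\sigma|\nabla w|^2=0$, and thus $w=0$.

It follows that
$$\sum_iz_iv_i=\sum_iz_iN_i+\mathcal S\rho\in H^{s_0}_{loc}(\R^n),$$
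which is a contradiction. So the range has infinite codimension. In particular, neither $\lambda I-\KK^*$ nor its transpose $\lambda I-\KK$ is a Fredholm operator.
\fiproof

\section{A final remark}

The Lipschitz constant of our graphs is determined by how long the random walk has to be followed, and we have not estimated it. The Lipschitz character of the domains must degenerate as $k\to0$ in Theorem \ref{teo1}, and as $|\lambda|\to\infty$ in Theorem \ref{teo3}. Indeed, the norm of $B$ on $W^{\alpha,p}(\Omega)$, for $\alpha p<1$, and the norm of $\KK$ on $L^2(\partial\Omega)$ are controlled by it. We do not know the smallest Lipschitz constant for which a given $k$ or $\lambda$ is bad. Nor have we treated systems. It would be interesting to know whether the monotonicity condition of \cite{ES} is also necessary for the Lam\'e system.

\end{document}
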